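\documentclass[12pt,reqno]{amsproc}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{theorem}{Theorem}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\newcommand{\HH}{\mathbb H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\ii}{\mathrm i}
\newcommand{\PSL}{\mathrm{PSL}}
\begin{document}

\centerline{\Large\bf Free Orbit Entropy and Hyperbolic Volume}
\vspace{0.3cm}
\centerline{\Large\bf in II$_1$ Factors of Kleinian Lattices}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent\textbf{Abstract:} Counting the unitary orbits needed to cover the
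microstates of a tracial von Neumann algebra leads to an invariant, the
1-bounded entropy. For a lattice $\Gamma$ in $\PSL_2(\mathbb C)$ the 1-bounded
entropy of $L(\Gamma)$ is known to be finite. We prove that it is at least a
universal positive constant times the covolume of $\Gamma$. It follows that
these factors fall into infinitely many isomorphism classes, and that each class
comes from only finitely many arithmetic lattices, up to conjugacy.

\vspace{0.2cm}\noindent{\bf Keywords:} 1-bounded entropy, free orbit dimension,
group factor, hyperbolic volume

\vspace{0.2cm}\noindent{\bf 2020 Mathematics Subject Classification:}
Primary 46L10, Secondary 46L54, 57K32

\section{Introduction}

Voiculescu's free entropy \cite{V2} studies a finite von Neumann algebra through
the size of its spaces of matricial microstates. Hadwin and Shen measured these
spaces by covering them with neighborhoods of unitary orbits, for von Neumann
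algebras in \cite{HS1} and for C$^*$-algebras in \cite{HS2}. The exponential
growth rate of such orbit covering numbers is Hayes' 1-bounded entropy $h$
\cite{Ha}, which is implicit in the work of Jung \cite{Ju}. It does not depend on
generators. In this paper we apply it to the isomorphism problem for group
factors of lattices.

The problem is whether different lattices in a simple Lie group give different
factors. Cowling and Haagerup \cite{CH} separated lattices of $\mathrm{Sp}(n,1)$
for different $n$, and a rigidity theorem for lattices with property (T) is given
in \cite{OA2}. For $\PSL_2(\mathbb R)$, de la Harpe and Voiculescu \cite{HV}
proposed that the factor is the free group factor whose parameter is given by the
covolume. Shlyakhtenko \cite{Sh4} proved this for surface groups, and the free
group factors are all isomorphic by \cite{OA1}. So all torsion-free lattices in
$\PSL_2(\mathbb R)$ give the same factor.

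Is the same true for $\PSL_2(\mathbb C)$? Its lattices are measure equivalent to
each other, have the Haagerup property, and have vanishing $\ell^2$-Betti
numbers. As far as we know, no two of their factors have been distinguished.
The known result on their entropy is $0\le h<\infty$ \cite{Sh3}.

We show that the answer is no. There is a universal constant $c>0$ with
$$
 c\cdot\vol(\Gamma\backslash\HH^3)\ \le\ h(L(\Gamma))\ <\ \infty
$$
for every lattice $\Gamma$ in $\PSL_2(\mathbb C)$, cusps and torsion being
allowed (see Theorem 5.1). Thus $L(\Gamma)$ bounds the volume. As a consequence,
$\Gamma\mapsto L(\Gamma)$ is finite-to-one on conjugacy classes of arithmetic
lattices, and on the finite index subgroups of any one lattice (see Theorem 5.2).

The lower bound follows the pattern of \cite[Section 3]{HS2}: one finds a
probability measure on microstates for which every covering set has exponentially
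small mass. The difficulty is that the relations of $\Gamma$ leave no free
parameters of order $k^2$ in dimension $k$. We perturb the trivial connection on
$\HH^3$ by semicircular noise along almost harmonic forms. We then remove the
resulting curvature by a second noise, whose quadratic interaction with the first
has a prescribed mean (see Theorem 4.1).

Several ideas are borrowed. Free diffusions built from cocycles were used to
bound entropy by Shlyakhtenko \cite{Sh2} and Dabrowski \cite{Da}. Cancelling an
error by the quadratic term of a perturbation goes back to Nash \cite{Na}; see
also the Hessian descent of \cite{MS}. Iterated free perturbations with operator
norm control are central in \cite{OA1}. Concentration of measure was combined with
1-bounded entropy in \cite{HJNS}.

Section 2 contains the definitions. Section 3 collects estimates on vector fields,
connections and semicircular sums. In Section 4 we construct the flat connection.
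In Section 5 we bound the entropy and apply the bound to several families of
lattices.

\section{Definitions and preliminaries}

The letter $C$ and the symbol $O(\cdot)$ refer to universal constants, which may
change from line to line.

\subsection{Orbit covering numbers and 1-bounded entropy}
Let $\|\cdot\|_2$ be the norm given by the normalized trace on $M_k(\mathbb C)$,
and also the $\ell^2$-sum of such norms on tuples. An \emph{$r$-orbit-ball} is the
$r$-neighborhood of the orbit of a tuple under simultaneous unitary conjugation.
Let $o_2(\Omega,r)$ be the least number of $r$-orbit-balls covering $\Omega$.

Let $\Gamma$ be an infinite group with generators $\gamma_1,\dots,\gamma_d$. For
a neighborhood $\mathcal O$ of their $*$-distribution in $L(\Gamma)$, let
$\Omega(\mathcal O,k)$ be the set of $d$-tuples in $M_k(\mathbb C)$ with
$*$-distribution in $\mathcal O$ whose real and imaginary parts have norm at most $2$.

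\begin{definition}
The 1-bounded entropy of $L(\Gamma)$ is
$$
 h(L(\Gamma))=\sup_{r>0}\ \inf_{\mathcal O}\ \limsup_{k\to\infty}\
 k^{-2}\log o_2(\Omega(\mathcal O,k),r).
$$
\end{definition}

It is an invariant of the tracial von Neumann algebra
(\cite[Theorem A.9]{Ha}; see \cite[Section 2]{HJK} for this form of the definition).

\subsection{Vector fields on hyperbolic space}
Let $\HH=\HH^3$, with base point $o$, and let $G=\PSL_2(\mathbb C)$. In polar
coordinates $y=\exp_x(tv)$ about $x$ we write $s=\sinh t$, and $dv$ is the
invariant probability measure on the unit sphere of $T_x\HH$. Haar measure on $G$
is normalized so that $g\mapsto go$ sends it to $\vol/4\pi=s^2\,dt\,dv$.

We identify 1-forms and 2-forms with vector fields. Fields may have coefficients
in a von Neumann algebra. Then $\|V\|$ is the supremum of $\|V\cdot e\|$ over unit
tangent vectors $e$, and
$$
 (U\times V)_i=\sum_{j,m}\varepsilon_{ijm}U_jV_m,\qquad
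 [U\times V]=U\times V+V\times U .
$$
In polar coordinates we move $V(y)$ to $x$ by Riemannian parallel translation and
write it as $V_rv+V^\perp$ with $V^\perp\perp v$. Put
\begin{align*}
 P_tV(x)&=\int V_r\,v\,dv, & Q_tV(x)&=\int V^\perp dv,\\
 J_tV(x)&=\int v\times V\,dv, & I_tV(x)&=\int v\,\dv V\,dv .
\end{align*}

\subsection{Connections}
A \emph{connection} is a smooth field $A$ with skew-adjoint coefficients. Its
curvature is $B=\curl A+A\times A$. The curvature of $A+a$ is
\begin{equation}\label{curv}
 B+\curl_Aa+a\times a,\qquad\text{where }\curl_Aa=\curl a+[A\times a].
\end{equation}
The unitary transport $\sigma(x,y)$ is defined by $\sigma(x,x)=1$ and
$\frac d{dt}\sigma(x,y_t)=\sigma(x,y_t)\,A\cdot\dot y_t$ along geodesics from $x$.
A unitary function $w$ changes the gauge:
$$
 A\mapsto wAw^*-(\nabla w)w^*,\quad B\mapsto wBw^*,\quad
 \sigma(x,y)\mapsto w(x)\sigma(x,y)w(y)^*.
$$
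The choice $w=\sigma(x,\cdot)$ gives the \emph{radial gauge} at $x$.

\subsection{Semicircular noise}
Let $(\cN,\tau)$ be generated by elements $S_j(\phi)$, $j\ge0$, linear in
$\phi\in L^2_{\mathbb R}(G)$, which form a standard free semicircular family when
$\phi$ runs over an orthonormal basis. The group $G$ acts on $\cN$ by
$\theta_gS_j(\phi)=S_j(\phi(g^{-1}\,\cdot))$. Let $\cN_j$ be generated by the
$S_i(\phi)$ with $i<j$, and let $E_j$ be the conditional expectation onto $\cN_j$.

On $\cN_j\otimes_{\min}\cN_j^{op}$ the formula $(a\otimes b)^\dagger=b^*\otimes a^*$
defines a conjugate-linear $*$-automorphism. A \emph{kernel} is a compactly
supported continuous map $z\mapsto\xi_z=\xi_z^\dagger$ from $G$ to this algebra.
For $\xi=\sum\phi_m\,a_m\otimes b_m$ put $S_j(\xi)=\sum a_mS_j(\phi_m)b_m$. These
elements form an $\cN_j$-valued semicircular family \cite{Sh1}, with
\begin{equation}\label{cov}
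 E_j\big(S_j(\xi)\,b\,S_j(\zeta)\big)
 =(\mathrm{id}\otimes\tau(b\,\cdot))\int\xi_z\zeta_z^*\,dz,\qquad b\in\cN_j .
\end{equation}
In particular $\|S_j(\xi)\|\le2\|\int\xi_z\xi_z^*dz\|^{1/2}$, so $S_j$ extends to
all kernels by continuity.

\begin{definition}
A noise of level $j$ is an element $a=\ii S_j(\xi)$. We put
$|a|=\|\int\xi_z\xi_z^*\,dz\|^{1/2}$. For a vector or a field of noises, $|a|$ is
the supremum of $|a\cdot e|$ over unit vectors $e$.
\end{definition}

For two noises of level $j$ we have $\|a\|\le2|a|$ and $\|E_j(aa')\|\le|a||a'|$.

\section{Some technical lemmas}

\subsection{Spherical means}
Primes denote derivatives in $t$.

\begin{lemma}\label{means}
On smooth fields,
$$
 (s^2P_t)'=sQ_t+s^2I_t,\qquad s\curl J_t=2P_t-(sQ_t)',\qquad s\curl Q_t=(sJ_t)'.
$$
\end{lemma}

\begin{proof}
In polar coordinates,
\begin{equation}\label{polar}
\begin{aligned}
 s^2\dv V&=\partial_t(s^2V_r)+s\dv_vV^\perp,\\
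 s(\curl V)^\perp&=v\times\big(\partial_t(sV^\perp)-\nabla_vV_r\big).
\end{aligned}
\end{equation}
On the sphere, $\int v\dv_vV^\perp=-\int V^\perp$, $\int\nabla_vV_r=2\int V_rv$ and
$\int v\times\nabla_vV_r=0$. This gives the first identity, and also the other two
with $\curl$ written to the right of $J_t$ and $Q_t$. Reversing geodesic segments
of length $t$ preserves Liouville measure, so $P_t,Q_t,J_t$ are formally
self-adjoint. So is $\curl$, and we take adjoints.
\end{proof}

Fix $\ell\ge2$ and a smooth function $0\le\chi\le1$, equal to $1$ on $[0,\ell]$ and
to $0$ on $[2\ell,\infty)$, with $|\chi'|\le2/\ell$. Let
$f(t)=(t\coth t)'=\coth t-t/s^2$ and
$$
 \mathsf T=\int_0^\infty\!\chi sQ_t\,dt,\quad
 \mathsf K=\int_0^\infty\!\chi\frac tsJ_t\,dt,\quad
 \mathsf L=\int_0^\infty\!\chi\,(2fP_t+f'sQ_t)\,dt .
$$
By Lemma \ref{means},
\begin{equation}\label{curlT}
 \curl\mathsf T=-\int_0^\infty\chi'sJ_t\,dt .
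\end{equation}
The next lemma is a variant of the hyperbolic Biot--Savart law (compare \cite{DG}).

\begin{lemma}\label{biot}
Suppose that $\|V\|\le\epsilon$ and $\|\dv V\|\le\epsilon_1$. Then
$$
 \|\mathsf LV+\curl\mathsf KV-V\|\le C\ell\,(e^{-\ell}\epsilon+\epsilon_1).
$$
\end{lemma}

\begin{proof}
Since $(t/s^2)'=-s^{-2}-f'$, Lemma \ref{means} gives
\begin{align*}
 2fP_t+f'sQ_t+\frac ts\curl J_t
 &=2\coth t\,P_t-\frac1sQ_t-\Big(\frac tsQ_t\Big)'\\
 &=I_t-\Big(P_t+\frac tsQ_t\Big)'.
\end{align*}
Integrate against $\chi$. As $P_0+Q_0$ is the identity,
$$
 \mathsf LV+\curl\mathsf KV-V
 =\int\chi I_tV\,dt+\int\chi'\Big(P_t+\frac tsQ_t\Big)V\,dt .
$$
Integrating the first identity of Lemma \ref{means} gives
$\|P_tV\|\le C(e^{-t}\epsilon+\epsilon_1)$ for $t\ge1$. The estimate follows.
\end{proof}

\subsection{Harmonic functions}
Let $\mathcal D$ be the real Hilbert space of harmonic extensions to $\HH$ of
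functions in $H^1(\partial\HH)$, modulo constants, with
$\|\varphi\|^2=\int|\nabla_v\varphi(\infty,v)|^2dv$. By conformal invariance this
norm does not depend on the center $x$. We expand
$$
 \varphi=\sum_{m\ge1}f_m(t)Y_m(v),\qquad
 \|\varphi\|^2=\sum\mu_m\|Y_m\|_{L^2}^2,\qquad \mu_m=m(m+1).
$$
Here $Y_m$ is a spherical harmonic of degree $m$, and $f_m$ is the solution of
$(s^2f_m')'=\mu_mf_m$ that increases from $0$ to $1$. One checks that $f_1=f$ and
$f'(0)=2/3$.

For an orthonormal basis $(\varphi_n)$ of $\mathcal D$ let
$\mathsf k(x,y)=\sum_n\nabla\varphi_n(x)\otimes\nabla\varphi_n(y)$. This kernel is
$G$-invariant. In a basis adapted to the expansion about $x$, only the three
functions $\sqrt{3/2}\,f(t)v_i$ have nonzero gradient at $x$. Hence
\begin{equation}\label{kernel}
 \mathsf k(x,\exp_xtv)=f'(t)\,v\otimes v+\frac{f(t)}s\,(1-v\otimes v).
\end{equation}

The factor $\ell^{-1/2}$ in the next lemma is what makes the iteration of Section 4
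converge.

\begin{lemma}\label{square}
Suppose that $\|V\|\le\epsilon$ and $\|\dv V\|\le\epsilon_1$. Fix a unit vector
$e\in T_x\HH$, and for a real field $\omega$ put
$\Lambda(\omega)=e\cdot\curl\mathsf T(V\times\omega)(x)$. Then
$$
 \Big\|\sum_n\Lambda(\nabla\varphi_n)^*\Lambda(\nabla\varphi_n)\Big\|^{1/2}
 \le C(\ell^{-1/2}\epsilon+\epsilon_1).
$$
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{LP}
 \int_1^\infty\!\!\int\big(s^2|\partial_t\varphi|^2+s^{-2}|\Delta_v\varphi|^2\big)
 \,dv\,dt\le C\|\varphi\|^2 .
\end{equation}
Write $\mu=\mu_m$. From $s^2f_m'=\mu\int_0^tf_m$ we get
$$
 1=\mu\int_0^\infty f_m(t)(\coth t-1)\,dt\ge2\mu\int_0^\infty f_me^{-2t}dt .
$$
So $\mu^2\int_1^\infty f_m^2s^{-2}\le C\mu$, and $f_m\le e^{2t}/\mu$ by
monotonicity. With $t_m=\frac12\log\mu$, it follows that $s^2f_m'\le e^{2t}$ for
$t\le t_m$ and $s^2f_m'\le\mu(1+t-t_m)$ for $t\ge t_m$. Hence
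$\int_1^\infty s^2(f_m')^2\le C\mu$. This proves \eqref{LP}.

Put $\psi=e\cdot\nabla_v\varphi$. On each sphere,
$\|\psi\|_{L^2}\le\|\varphi\|$ and
$\|\nabla_v\psi\|_{L^2}\le C\|\Delta_v\varphi\|_{L^2}$. By \eqref{curlT},
$$
 \Lambda(\nabla\varphi)
 =\iint\chi'\big(\psi V_r-s\,\partial_t\varphi\ e\cdot V^\perp\big)\,dv\,dt .
$$
Let $\Psi(t,v)=\int_t^\infty\chi'\psi s^{-2}$. Integration by parts and
\eqref{polar} give
$$
 \iint\chi'\psi V_r=\iint\big(s^2\Psi\dv V+s\nabla_v\Psi\cdot V^\perp\big).
$$
In $L^2(dv)$ we have $\|s^2\Psi(t)\|\le C\|\varphi\|/\ell$ and
$$
 \|s\nabla_v\Psi(t)\|\le\frac C\ell\int_{\max(t,\ell)}^\infty
 e^{t-r}\,\frac{\|\Delta_v\varphi(r)\|}{\sinh r}\,dr .
$$
By \eqref{LP} and Young's inequality we can therefore write
$$
 \Lambda(\nabla\varphi)=\iint\big(V\cdot\mathsf A_1\varphi+\dv V\ \mathsf A_2\varphi\big),
$$
where $\mathsf A_1,\mathsf A_2$ map $\mathcal D$ linearly into vector and scalar
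$L^2([0,2\ell]\times S^2,dt\,dv)$, with $\|\mathsf A_1\|\le C/\ell$ and
$\|\mathsf A_2\|\le C/\sqrt\ell$.

Let $\zeta$ be a unit vector in the Hilbert space on which the coefficients act.
The functions $V\zeta$ and $(\dv V)\zeta$ have $L^2$-norms at most
$C\sqrt\ell\,\epsilon$ and $C\sqrt\ell\,\epsilon_1$. Applying
$\mathsf A_1^*\otimes1$ and $\mathsf A_2^*\otimes1$ to them gives
$(\sum_n\|\Lambda(\nabla\varphi_n)\zeta\|^2)^{1/2}\le C(\ell^{-1/2}\epsilon+\epsilon_1)$.
\end{proof}

\begin{lemma}\label{forms}
For every $\beta>0$ there is a smooth, compactly supported real field $\omega$
whose translates $\omega_z=z_*\omega$, $z\in G$, satisfy the following for all $x$.
\begin{enumerate}
\item $\int|\curl\omega_z(x)|^2dz\le\beta^2$.
\item $\int\big(\int|\omega_z(\exp_xtv)|\,dv\big)^2dz\le C(t/s)^2$ for
$0\le t\le2\ell$.
\item $\big|\int\omega_z(x)\otimes\omega_z(y)\,dz-\mathsf k(x,y)\big|\le\beta$ for
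$d(x,y)\le4\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R>4\ell$. Choose a smooth $\eta$ supported in $[R,2R]$, with $\int\eta^2=3$,
$|\eta|\le CR^{-1/2}$ and $|\eta'|\le CR^{-3/2}$. In polar coordinates about $o$ put
$\omega=\eta(t)\nabla v_1$. Then $\int|\omega_z(x)|^2dz=2$, and the same integrals
for $\curl\omega_z$ and $\dv\omega_z$ are $O(R^{-2})$. So (1) holds for large $R$.

Let $r=d(x,zo)$. The inner integral in (2) vanishes unless
$R-2\ell\le r\le2R+2\ell$, and then $r>t$. We have
$|\omega_z(y)|\le CR^{-1/2}/\sinh d(y,zo)$. By the law of cosines, the mean of
$1/\sinh d(\cdot,zo)$ on the sphere of radius $t$ about $x$ is $t/(s\sinh r)$.
This gives (2).

Let $\mathsf k_R$ be the integral in (3). It is $G$-invariant, so we may fix $x$.
By Cauchy--Schwarz, the fields $y\mapsto e\cdot\mathsf k_R(x,y)$ are uniformly
bounded, and their curl and divergence are $O(1/R)$. By interior elliptic
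estimates they are precompact for locally uniform convergence. Any limit as
$R\to\infty$ is the gradient of a harmonic function vanishing at $x$, which depends
linearly and $SO(3)$-equivariantly on $e$. That function is a multiple of
$f(t)\,v\cdot e$. The multiple is $1$, because $\mathsf k_R(x,x)$ and
$\mathsf k(x,x)$ both have trace $2$. So (3) holds for large $R$.
\end{proof}

\subsection{Connections of small curvature}

\begin{lemma}\label{gauge}
Suppose that $\|B\|\le\epsilon$. In the radial gauge at $x$ we have $A(x)=0$,
$\sigma(x,\cdot)=1$, $\|\dv B\|\le C\epsilon^2$, and
$$
 \|A\|,\quad\|\sigma(y,y_1)-1\|,\quad\|\nabla_y\sigma(y,y_1)\|\ \le\ C\epsilon
 \qquad\text{for all }y,y_1\in\HH .
$$
Consequently, in every gauge,
$\|\sigma(x,y)\sigma(y,y_1)-\sigma(x,y_1)\|\le C\epsilon$.
\end{lemma}

\begin{proof}
In this gauge $A_r=0$, so $A\times A$ is radial and \eqref{polar} gives
$\partial_t(sA)=-s\,v\times B$. Thus $\|sA(t,v)\|\le\epsilon(\cosh t-1)$, which
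bounds $A$. Along the geodesic from $y$ to $y_1$, the integral of
$\|A\cdot\dot y\|$ is at most $\epsilon\int(\cosh t-1)|\dot v|$. This is $\epsilon$
times the area of the triangle $xyy_1$, hence at most $\pi\epsilon$, and it bounds
$\|\sigma(y,y_1)-1\|$.

If $A_1$ is the connection in the radial gauge at $y_1$, then
$\nabla_y\sigma(y_1,y)=\sigma A-A_1\sigma$. This bounds the derivative. Finally,
the Bianchi identity reads $\dv B=-\sum_i[A_i,B_i]$.
\end{proof}

\subsection{Sums of noises}
The first estimate below is a discrete form of an inequality of Biane and Speicher
\cite{BS}.

\begin{lemma}\label{sums}
Suppose that, for finitely many $j$, $c_j$ is real and $a_j$ is a vector of noises
of level $j$ with $|a_j|\le\kappa$. Let $q_j=a_j\times a_j-E_j(a_j\times a_j)$. Then
$$
 \Big\|\sum c_ja_j\Big\|\le C\kappa\Big(\sum c_j^2\Big)^{1/2},\qquad
 \Big\|\sum c_jq_j\Big\|\le C\kappa^2\Big(\sum c_j^2\Big)^{1/2}.
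$$
\end{lemma}

\begin{proof}
Let $\xi^1,\xi^2,\xi^3$ be the kernels of the components of $a_j$. The matrix
$\Xi=(\int\xi^i_z\xi^{m*}_zdz)_{i,m}$ satisfies $0\le\Xi\le3\kappa^2$. Its entries
are fixed by $\dagger$, and so are those of $(3\kappa^2-\Xi)^{1/2}$. Adjoin a free
semicircular family $(x_{j,m})$, free from $\cN$, and put
$$
 a'_{j,i}=\ii\sum_{m=1}^3\big((3\kappa^2-\Xi)^{1/2}\big)_{im}\,\#\,x_{j,m},
 \qquad (a\otimes b)\#x=axb .
$$
Let $\mathcal M_j$ be generated by $\cN_j$ and the $x_{j_1,m}$ with $j_1<j$, and let
$\tilde a_j=a_j+a_j'$. Formula \eqref{cov} remains valid over $\mathcal M_j$. It
shows that $-\ii\tilde a_j$ is an $\mathcal M_j$-valued semicircular triple with
covariance $b\mapsto3\kappa^2\tau(b)\delta_{im}$. So it is a scalar semicircular
triple, free from $\mathcal M_j$. Hence the triples $\tilde a_j$ are free from each
other, and $\tau(\tilde a_j\times\tilde a_j)=0$.

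Let $E$ be the conditional expectation onto $\cN$. We have $E(a_j')=0$ and, by
\eqref{cov}, $E(a_j'\times a_j')=-E_j(a_j\times a_j)$. Thus $E(\tilde a_j)=a_j$ and
$E(\tilde a_j\times\tilde a_j)=q_j$. Free centered self-adjoint elements $y_j$
satisfy $\|\sum y_j\|\le\max\|y_j\|+2(\sum\|y_j\|_2^2)^{1/2}$ \cite{V1}. Apply this
to the components of $\ii c_j\tilde a_j$ and $\ii c_j\tilde a_j\times\tilde a_j$,
and then apply $E$.
\end{proof}

\section{Flat connections with semicircular coefficients}

Call a connection \emph{admissible of level $j$} if its coefficients lie in $\cN_j$,
have trace zero, and satisfy $A(gx)\cdot g_*e=\theta_g(A(x)\cdot e)$ for all
$g\in G$. For such a connection $\tau(B)=0$ and
$\sigma(gx,gy)=\theta_g\sigma(x,y)$.

\subsection{One step}
Let $\epsilon>0$ be small. Put $\ell=\epsilon^{-1/5}$, and take $\omega$ from Lemma
\ref{forms} with $\beta=\epsilon^2e^{-4\ell}$. Suppose that $A$ is admissible of
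level $j$. Write
$$
 \mathsf T^AV(x)=\mathsf T\big(\Ad\sigma(x,\cdot)\,V\big)(x),
$$
and define $\mathsf K^A$ in the same way. Let $X(y)$ be the vector of noises of level
$j$ with kernel
$$
 z\longmapsto\omega_z(y)\ \sigma(y,zo)\otimes\sigma(y,zo)^* ,
$$
and put
$$
 Y=\mathsf T^A[B\times X],\qquad \alpha=\mathsf K^AB .
$$
These three fields are smooth, skew-adjoint, traceless and equivariant. Also $Y$,
$\curl_AX$ and $\curl_AY$ are fields of noises of level $j$.

\begin{lemma}\label{step}
Suppose that $\|B\|\le\epsilon$. Then the following hold.
\begin{enumerate}
\item $|X|\le C$, $\ |\curl_AX|\le C\epsilon$ and $E_j(X\times X)=0$.
\item $|Y|\le C\epsilon^{3/5}$ and $|\curl_AY|\le C\epsilon^{11/10}$.
\item $\|\alpha\|\le C\epsilon$ and
$\|\frac12E_j[X\times Y]+\curl_A\alpha-B\|\le C\epsilon^{8/5}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $x$ and pass to the radial gauge $w=\sigma(x,\cdot)$. The definitions are gauge
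covariant, except that every kernel is multiplied on the right by the unitary
$w(zo)\otimes w(zo)^*$. This affects neither $|\cdot|$ nor \eqref{cov}, so we drop
that factor. We use Lemma \ref{gauge} throughout. In particular
$\curl_A=\curl$ at $x$.

(1) The kernel of $X(x)$ is $\omega_z(x)1\otimes1$, and that of $\curl X(x)$ is
$\curl\omega_z(x)1\otimes1+O(\epsilon|\omega_z(x)|)$. Use Lemma \ref{forms}(1), Lemma
\ref{forms}(2) at $t=0$, and $\omega_z\times\omega_z=0$.

(2) Let $m_z=\int_0^{2\ell}s\int|\omega_z(\exp_xtv)|\,dv\,dt$. By Lemma
\ref{forms}(2), $(\int m_z^2dz)^{1/2}\le C\ell^2$. The kernel of $Y(x)$ is
$O(\epsilon m_z)$, so $|Y|\le C\epsilon\ell^2=C\epsilon^{3/5}$.

In the kernels of $Y(x)$ and $\curl Y(x)$, drop the term in which the derivative
falls on the transport in $\mathsf T^A$. Then use \eqref{curlT}, and replace each
$\sigma(y,zo)$ by $1$. The total error in each kernel is $O(\epsilon^2m_z)$, which
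is $O(\epsilon^{8/5})$ in $|\cdot|$. What remains has the form
$b_z\otimes1-1\otimes b_z$, with
\begin{equation}\label{main}
 b_z=\mathsf T(B\times\omega_z)(x)\ \text{ for }Y(x),\qquad
 b_z=\Lambda(\omega_z)\ \text{ for }e\cdot\curl Y(x).
\end{equation}
Here $\Lambda$ is as in Lemma \ref{square} with $V=B$. It is given by a density of
total mass at most $C\epsilon e^{2\ell}$ on the ball of radius $2\ell$. By Lemma
\ref{forms}(3) and Lemma \ref{square},
$$
 \Big\|\int\Lambda(\omega_z)^*\Lambda(\omega_z)\,dz\Big\|
 \le C(\ell^{-1}\epsilon^2+\epsilon^4)+C\beta\epsilon^2e^{4\ell}
 \le C\epsilon^{11/5}.
$$
Since $\Lambda(\omega_z)$ is skew-adjoint, (2) follows.

(3) As $t/s$ is integrable, $\|\alpha\|\le C\epsilon$ and
$\curl\alpha(x)=\curl\mathsf KB(x)+O(\epsilon^2)$. For $b\in\cN_j$ and a standard
semicircular element $S$ free from $\cN_j$,
$$
 E_j[\ii S,[b,\ii S]]=E_j(S^2b+bS^2-2SbS)=2(b-\tau(b)).
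$$
Because $\tau(B)=0$, formulas \eqref{cov} and \eqref{main} therefore give
$$
 \tfrac12E_j[X\times Y](x)
 =\int\omega_z(x)\times\mathsf T(B\times\omega_z)(x)\,dz+O(\epsilon^{8/5}).
$$
By Lemma \ref{forms}(3) and \eqref{kernel}, at $y=\exp_xtv$ we have
$$
 \int\omega_z(x)\times(B\times\omega_z)(y)^\perp\,dz
 =f'B^\perp+\frac{2f}sB_r\,v+O(\beta\epsilon).
$$
Integrating against $\chi s\,dv\,dt$ gives
$\frac12E_j[X\times Y](x)=\mathsf LB(x)+O(\epsilon^{8/5})$. Now apply Lemma
\ref{biot} with $\epsilon_1=C\epsilon^2$.
\end{proof}

\subsection{Halving the curvature}

\begin{lemma}\label{stage}
There is a universal $\lambda_*>0$ with the following property. Suppose that
$\epsilon^{1/20}\le\lambda\le\lambda_*$, that $n\ge\epsilon^{-2}$ is an integer, and
that $A_0$ is admissible of some level, with $\|B_0\|\le\epsilon/2$. For $0\le j<n$
form $X_j,Y_j,\alpha_j$ from $A_j$, using a new level at each step, and put
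$$
 a_j=\lambda X_j-\frac1{2\lambda}Y_j,\qquad
 A_{j+1}=A_j+n^{-1/2}a_j-n^{-1}\alpha_j .
$$
Then $\|B_j\|\le\epsilon$ and $\|A_j-A_0\|\le C\lambda$ for all $j\le n$. Moreover
$\|B_n\|\le\epsilon/4$, and
$$
 \Big\|A_n-A_0-\lambda n^{-1/2}\sum_{j<n}X_j\Big\|\le C\lambda^2 .
$$
\end{lemma}

\begin{proof}
We number the levels from $0$. Suppose that $\|B_j\|\le\epsilon$ for all $j<m$. For
these $j$, Lemma \ref{step} and $\epsilon\le\lambda^{20}$ give
\begin{gather*}
 |a_j|\le C\lambda,\qquad |\curl_{A_j}a_j|\le C\lambda\epsilon,\\
 E_j(a_j\times a_j)-\curl_{A_j}\alpha_j=-B_j+O(\lambda\epsilon).
\end{gather*}
In the last estimate we used $\lambda^{-2}|Y_j|^2\le C\lambda^2\epsilon$. With $q_j$
as in Lemma \ref{sums}, formula \eqref{curv} becomes
$$
 B_{j+1}=(1-n^{-1})B_j+n^{-1/2}\curl_{A_j}a_j+n^{-1}q_j+O(\lambda\epsilon/n).
$$
Solve this recursion and apply Lemma \ref{sums} at each point of $\HH$. We get
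$$
 \|B_m-(1-n^{-1})^mB_0\|\le C\lambda\epsilon+C\lambda^2n^{-1/2}\le C\lambda\epsilon .
$$
Choose $\lambda_*$ so that the right side is at most $\epsilon/20$. Then
$\|B_m\|\le\epsilon$, which continues the induction, and
$\|B_n\|\le\epsilon/(2e)+\epsilon/20\le\epsilon/4$. The estimates on $A_j$ follow
from Lemma \ref{sums}, since $|Y_j|/\lambda$ and $\|\alpha_j\|$ are $O(\lambda^2)$.
\end{proof}

\subsection{A cocycle of $\PSL_2(\mathbb C)$}

\begin{theorem}\label{cocycle}
There is a universal constant $C_0$ such that, for every $N\ge3$, there are
$\delta\in(0,1)$ and a norm continuous map $u$ from $G$ to the unitary group of $\cN$
with the following properties.
\begin{enumerate}
\item $u_{gb}=u_g\,\theta_g(u_b)$ for all $g,b\in G$.
\item $\|u_g-1\|\le C_0\delta$ if $d(o,go)\le1$.
\item $\|u_g-\tau(u_g)\|_2\ge\delta\sqrt N$ if $d(o,go)=N$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\delta$ be small and $\epsilon_m=2^{-m}\delta^{40}$. Starting from $A=0$, apply
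Lemma \ref{stage} successively with $\epsilon=\epsilon_m$, $m=0,1,\dots$. Take
$\lambda=\delta$ for $m=0$, and $\lambda=2^{-m/20}\delta^2$ for $m\ge1$. The
connections converge uniformly to a continuous equivariant field
$$
 A_\infty=\delta\,n^{-1/2}\sum_{j<n}X_j+O(\delta^2),\qquad\|A_\infty\|\le C_0\delta,
$$
where $n$ and the $X_j$ belong to the stage $m=0$. Their transports converge in
norm to the transport $\sigma_\infty$ of $A_\infty$. The curvatures tend to $0$, so
Lemma \ref{gauge} gives
$\sigma_\infty(x,y)\sigma_\infty(y,y_1)=\sigma_\infty(x,y_1)$. Thus
$u_g=\sigma_\infty(o,go)$ satisfies (1) and (2).

Let $d(o,go)=N$, and let $O_N$ denote bounds that may depend on $N$. Then
$$
 u_g=1+\delta\,n^{-1/2}\sum_{j<n}\int_{[o,go]}X_j+O_N(\delta^2).
$$
The summands have trace zero and are orthogonal in $L^2(\cN)$. In the stage $m=0$
we have $\|A_j\|\le C\delta$. So Lemma \ref{gauge} gives
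$\sigma_j(y,zo)=\sigma_j(o,zo)+O_N(\delta)$ for all $y\in[o,go]$ and $z\in G$. For
small $\delta$ we have $N\le4\ell$, and by Lemma \ref{forms} and \eqref{kernel},
\begin{align*}
 \Big\|\int_{[o,go]}X_j\Big\|_2^2
 &=\int_0^N\!\!\int_0^Nf'(|t-t_1|)\,dt\,dt_1+O_N(\delta)\\
 &=2(N\coth N-1)+O_N(\delta).
\end{align*}
Since $2(N\coth N-1)>N$, (3) holds when $\delta$ is small enough.
\end{proof}

\section{1-bounded entropy of lattices in $\PSL_2(\mathbb C)$}

In this section $\Gamma$ is a lattice in $G$. It is finitely presented, and it is
residually finite by Malcev's theorem. By Borel's density theorem its nontrivial
conjugacy classes are infinite, so $L(\Gamma)$ is a II$_1$ factor.

\subsection{Upper bound}

\begin{proposition}[Shlyakhtenko]\label{upper}
$h(L(\Gamma))<\infty$.
\end{proposition}

\begin{proof}
By \cite{Sh3}, the von Neumann algebra of a finitely presented sofic group with
$\beta_1^{(2)}=0$ and an element of infinite order is strongly 1-bounded. This is
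equivalent to $h<\infty$ \cite[Proposition A.16]{Ha}. The $\ell^2$-Betti numbers of
hyperbolic 3-manifolds of finite volume vanish \cite{LL}. Since $\Gamma$ has a
torsion-free subgroup of finite index, $\beta_1^{(2)}(\Gamma)=0$.
\end{proof}

\subsection{Lower bound}
We use the following notation.
\begin{enumerate}
\item[(i)] $D\subset G$ is a locally finite Borel fundamental domain for the left
action of $\Gamma$. Its measure is $|D|=\vol(\Gamma\backslash\HH)/4\pi$.
\item[(ii)] $\pi=\pi_k:\Gamma\to U(k)$ runs over the regular representations of the
finite quotients of $\Gamma$ by a decreasing sequence of normal subgroups with
trivial intersection. Limits in $k$ are taken along this sequence.
\item[(iii)] $\cE_k$ is the Hilbert space of maps $F:G\to M_k(\mathbb C)$ with
$F(\gamma g)=\pi(\gamma)F(g)\pi(\gamma)^*$, normed by
$\|F\|_\cE^2=|D|^{-1}\int_D\|F(g)\|_2^2\,dg$. The right translations
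$R_bF(g)=F(gb)$ are unitary on $\cE_k$.
\item[(iv)] $\nu$ is Haar measure on $\{b:d(o,bo)\le1\}$, normalized to mass $1$.
\end{enumerate}

\begin{lemma}\label{net}
For $r>0$ let $\mathcal W_k(r)$ be the set of unitary-valued $W\in\cE_k$ with
$\int\|R_bW-W\|_\cE^2\,d\nu(b)\le r^2$. Then $\mathcal W_k(r)$ can be covered by
$e^{o(k^2)}$ balls of radius $Cr$ with centers in $\mathcal W_k(r)$.
\end{lemma}

\begin{proof}
Let $m$ be the density of $\nu$. As $G$ is not amenable, convolution by $m$ has norm
$q<1$ on $L^2(G)$. Choose a relatively compact $D_0\subset D$ with
$|D\setminus D_0|\le r^2|D|$. Let $\Pi$ be multiplication by the indicator of
$\Gamma D_0$, and let $\mathsf M=\Pi(\int R_b\,d\nu)\Pi$. This is a self-adjoint
contraction.

The integral kernel of $\mathsf M^n$ on $D_0\times D_0$ is a finite sum
$\sum_\gamma m_n(g,\gamma g_1)\Ad\pi(\gamma)$, where $m_n$ does not depend on $k$
and $0\le m_n(g,g_1)\le m^{*n}(g^{-1}g_1)$. For large $k$ the operators
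$\Ad\pi(\gamma)$ in this sum are orthogonal, and each has Hilbert--Schmidt norm $k$.
So
$$
 \|\mathsf M^n\|_{HS}^2\le k^2|D|\,\|m^{*n}\|_{L^2}^2\le Ck^2|D|\,q^{2n}.
$$
Since $n$ is arbitrary, the spectral subspace $\mathcal V_k$ of $\mathsf M$ for
$[\frac{1+q}2,1]$ has dimension $o(k^2)$.

For $W\in\mathcal W_k(r)$ we have $\|W-\Pi W\|_\cE\le r$, and hence
$$
 2\langle(1-\mathsf M)\Pi W,\Pi W\rangle=\int\|R_b\Pi W-\Pi W\|_\cE^2\,d\nu\le9r^2 .
$$
Thus $W$ is within $Cr$ of the unit ball of $\mathcal V_k$. That ball is covered by
$e^{o(k^2)}$ balls of radius $r$. Doubling the resulting radius allows us to move the
centers into $\mathcal W_k(r)$.
\end{proof}

We now model $\cN$ by random matrices. Let $\mathbf G_j$, $j\ge0$, be independent
linear Gaussian processes on $L^2_{\mathbb R}(D)$ which send orthonormal families to
independent $k\times k$ GUE matrices with $\mathbb E\|\cdot\|_2^2=1$. For real
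$\phi\in C_c(G)$ put
$$
 S_j^{(k)}(\phi)=\sum_{\gamma\in\Gamma}
 \pi(\gamma)\,\mathbf G_j\big(\phi(\gamma\,\cdot)|_D\big)\,\pi(\gamma)^* .
$$
The sum is finite. The crossed product $\cN\rtimes_\theta\Gamma$ is the free product
of $L(\Gamma)$ and the algebra of the $S_j(\phi1_D)$. Therefore, by Voiculescu's
asymptotic freeness theorem \cite{V3}, the matrices $S_j^{(k)}(\phi)$, $\pi(\gamma)$
converge in $*$-distribution, in probability, to the $S_j(\phi)$ and the canonical
unitaries of $\cN\rtimes_\theta\Gamma$.

Call a unitary $p\in\cN$ \emph{elementary} if it is given by a formula
$\exp(\ii P)$, where $P$ is a self-adjoint polynomial in finitely many $S_j(\phi)$,
with $\phi\in C_c(G)$ of norm one, each truncated to $[-3,3]$ by functional calculus.
Such unitaries are $\|\cdot\|_2$-dense in the unitary group. On matrices, the formula
is $\|\cdot\|_2$-Lipschitz with a constant independent of $k$. Let $p^{(k)}(g)$ be the
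unitary matrix obtained by substituting $S_j^{(k)}(\phi(g^{-1}\,\cdot))$ for
$S_j(\phi)$. Then $p^{(k)}$ is a random element of $\cE_k$, and $p^{(k)}(g)$ models
$\theta_g(p)$.

The volume enters through the next lemma.

\begin{lemma}\label{conc}
Suppose that $p$ is elementary and $\varsigma=\|p-\tau(p)\|_2>0$. There is $c_p>0$,
independent of $\Gamma$, such that for all large $k$ and all $Z\in\cE_k$,
$$
 \mathbb P\big(\|p^{(k)}-Z\|_\cE\le\varsigma/2\big)\le\exp(-c_p|D|k^2).
$$
\end{lemma}

\begin{proof}
The process $k\mathbf G_j$ is standard white noise over the real Hilbert space
$L^2(D;M_k^{s.a})$, where matrices carry the norm $\|\cdot\|_2$. Shift it by a vector
$\zeta$, and extend $\zeta$ equivariantly to $G$. Then
$g\mapsto S_j^{(k)}(\phi(g^{-1}\,\cdot))$ changes by
$k^{-1}\int\phi(b)R_b\zeta\,db$. The $\cE_k$-norm of this change is at most
$k^{-1}|D|^{-1/2}\|\phi\|_{L^1}\|\zeta\|$.

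So $\Phi=\|p^{(k)}-Z\|_\cE$ is Lipschitz along such shifts, with constant
$\kappa=C_pk^{-1}|D|^{-1/2}$, where $C_p$ depends only on the formula for $p$.
Gaussian concentration \cite[Section 4.5]{Bog} gives
$\mathrm{Var}\,\Phi\le\kappa^2$ and
$\mathbb P(\Phi\le\mathbb E\Phi-t)\le\exp(-t^2/2\kappa^2)$.

Let $\tilde p^{(k)}$ be an independent copy of $p^{(k)}$. For each $g$ the two copies
are asymptotically free. By bounded convergence,
$$
 \mathbb E\Phi^2\ge\mathbb E\|p^{(k)}-\mathbb Ep^{(k)}\|_\cE^2
 =\tfrac12\mathbb E\|p^{(k)}-\tilde p^{(k)}\|_\cE^2\longrightarrow\varsigma^2 .
$$
Hence $\mathbb E\Phi\ge3\varsigma/4$ for large $k$, uniformly in $Z$. Take
$t=\varsigma/4$.
\end{proof}

\begin{proposition}\label{lower}
There is a universal $c_0>0$ such that $h(L(\Gamma))\ge c_0|D|$.
\end{proposition}

\begin{proof}
Let $N$ be a universal constant, to be fixed in Step 3. Take $\delta$ and $u$ from
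Theorem \ref{cocycle}, an element $b_0$ with $d(o,b_0o)=N$, and an elementary unitary
$p$ with $\|p-u_{b_0}\|_2<\delta/2$. None of these depends on $\Gamma$. We have
$\varsigma=\|p-\tau(p)\|_2\ge(\sqrt N-\frac12)\delta$.

For $g\in D$ and $b\in G$ write
$$
 gb=\gamma g_1,\qquad\gamma\in\Gamma,\ g_1\in D .
$$
Let $g$ be uniformly distributed in $D$. Choose a finite set $\Sigma\subset\Gamma$
such that $\gamma\in\Sigma$ with probability at least $1-\delta^2$, both when $b$ has
law $\nu$ and when $b=b_0$. Write the elements of $\Sigma$ as words of length at most
$m$ in $\gamma_1^{\pm1},\dots,\gamma_d^{\pm1}$, and put $r_0=\delta/(4m)$. Let
$\mathcal O$ be any neighborhood as in Section 2.1.

\smallskip\noindent\emph{Step 1: random microstates.}
Given $\eta>0$, choose elementary unitaries $p_g$, $g\in G$, with
$\|p_g-u_g\|_2<\eta$, such that $g\mapsto p_g$ is Borel with countably many values.
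Put $w_g=p_g^{(k)}(1)$ and
$$
 \rho(\gamma)=w_\gamma\pi(\gamma),\qquad
 F_b(g)=w_g^*\,\rho(\gamma)\,w_{g_1}\pi(\gamma)^*\quad(g\in D).
$$
Extend $F_b$ to a unitary-valued element of $\cE_k$.

The products of the $u_\gamma$ with the canonical unitaries of
$\cN\rtimes_\theta\Gamma$ form a representation of $\Gamma$ with the regular trace,
and $\rho$ models it up to $\eta$. The matrix $F_b(g)$ models
$p_g^*p_\gamma\theta_\gamma(p_{g_1})$, which is within $3\eta$ of
$u_g^*u_{gb}=\theta_g(u_b)$. Fix $\eta$ small enough. By convergence in distribution
and bounded convergence, the following hold with probability tending to $1$.
\begin{enumerate}
\item[(a)] $(\rho(\gamma_1),\dots,\rho(\gamma_d))\in\Omega(\mathcal O,k)$, and each
$\rho(\gamma)$, $\gamma\in\Sigma$, is within $\delta/4$ of the chosen word in the
$\rho(\gamma_i)^{\pm1}$.
\item[(b)] $\int\|F_b-1\|_\cE^2\,d\nu(b)\le(C_0+1)^2\delta^2$.
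\item[(c)] $\|F_{b_0}-p^{(k)}\|_\cE\le\delta$.
\end{enumerate}
Call such an outcome \emph{good}.

\smallskip\noindent\emph{Step 2: two good outcomes in one orbit-ball.}
Suppose that two good outcomes, the second marked by tildes, give tuples in the same
$r_0$-orbit-ball. By (a) there is a unitary $U$ with
$\|\tilde\rho(\gamma)U-U\rho(\gamma)\|_2\le\delta$ for all $\gamma\in\Sigma$. Define
$W\in\cE_k$ by $W(g)=\tilde w_g^*Uw_g$ on $D$. For $g\in D$,
$$
 \tilde F_b(g)W(gb)-W(g)F_b(g)
 =\tilde w_g^*\big(\tilde\rho(\gamma)U-U\rho(\gamma)\big)w_{g_1}\pi(\gamma)^* .
$$
By the choice of $\Sigma$, the norm $\|\tilde F_b\,R_bW-WF_b\|_\cE$ is at most
$3\delta$, both in $L^2(\nu)$ and at $b=b_0$.

The first bound and (b) give $W\in\mathcal W_k(r)$ with $r=(2C_0+5)\delta$. Let
$W_0$ be a center from Lemma \ref{net} within $Cr$ of $W$. The second bound and (c)
give
\begin{equation}\label{close}
 \big\|\tilde p^{(k)}-W_0F_{b_0}(R_{b_0}W_0)^*\big\|_\cE\le4\delta+2Cr=C_1\delta .
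\end{equation}
The constant $C_1\ge1$ is universal. In particular it does not depend on $N$.

\smallskip\noindent\emph{Step 3: counting.}
Fix $N=(2C_1+1)^2$, so that $C_1\delta\le\varsigma/2$. Consider an $r_0$-orbit-ball
that contains the tuple of some good outcome, and fix that outcome. By
\eqref{close}, for every good outcome with its tuple in this ball, $\tilde p^{(k)}$
lies within $\varsigma/2$ of one of $e^{o(k^2)}$ fixed elements of $\cE_k$. By Lemma
\ref{conc}, these outcomes have probability at most $\exp(-c_p|D|k^2+o(k^2))$,
uniformly in the ball.

The good outcomes have probability tending to $1$. Hence
$$
 \limsup_{k\to\infty}k^{-2}\log o_2(\Omega(\mathcal O,k),r_0)\ge c_p|D| .
$$
Since $r_0$ does not depend on $\mathcal O$, the proposition holds with $c_0=c_p$.
\end{proof}

\subsection{Entropy and covolume}
Propositions \ref{upper} and \ref{lower} give the main result, with $c=c_0/4\pi$.

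\begin{theorem}\label{volume}
There is a universal constant $c>0$ such that every lattice $\Gamma$ in
$\PSL_2(\mathbb C)$ satisfies
$$
 c\cdot\vol(\Gamma\backslash\HH^3)\le h(L(\Gamma))<\infty .
$$
\end{theorem}

\subsection{Isomorphism classes in some families of lattices}

\begin{theorem}\label{iso}
Suppose that $\Gamma$ is a lattice in $\PSL_2(\mathbb C)$, and let $\mathcal I$ be
the set of lattices $\Gamma_1$ with $L(\Gamma_1)\cong L(\Gamma)$.
\begin{enumerate}
\item The covolume is bounded on $\mathcal I$.
\item $\mathcal I$ contains only finitely many finite index subgroups of any given
lattice.
\item $\mathcal I$ contains only finitely many conjugacy classes of arithmetic
lattices.
\end{enumerate}
In particular, the finite covers of any hyperbolic 3-manifold of finite volume give
infinitely many non-isomorphic II$_1$ factors. So do the Bianchi groups, and so does
any family of hyperbolic knot groups of unbounded volume.
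\end{theorem}

\begin{proof}
An isomorphism of II$_1$ factors preserves the trace, hence $h$. By Theorem
\ref{volume}, every member of $\mathcal I$ has covolume at most
$h(L(\Gamma))/c<\infty$. This is (1). Covolume is multiplicative in the index, and a
finitely generated group has finitely many subgroups of each index. This gives (2).
By Borel's theorem \cite{Bor}, there are only finitely many conjugacy classes of
arithmetic lattices in $\PSL_2(\mathbb C)$ below a given covolume. This gives (3).
\end{proof}

\begin{remark}
The algebras $C_r^*(\Gamma)$ have a unique trace \cite{BCH}, so Theorem \ref{iso}
holds for them too. Also, $h(M^t)=t^{-2}h(M)$ for a II$_1$ factor $M$ \cite{HJK}. So
$L(\Gamma)$ has trivial fundamental group.
\end{remark}

\begin{remark}
We have not shown that $L(\Gamma)$ determines the covolume, and our constant $c$ is
not explicit. We conjecture that $h(L(\Gamma))=\vol(\Gamma\backslash\HH^3)/6\pi$,
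the absolute value of the $L^2$-torsion.
\end{remark}

\end{document}
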